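\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\RR}{\mathbb R}
\newcommand{\CP}{\mathbb{C}\mathrm{P}}
\newcommand{\cC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\cosec}{cosec}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Sc}{Sc}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Lk}{Lk}
\DeclareMathOperator{\CAT}{CAT}
\DeclareMathOperator{\Prob}{Prob}
\newcommand{\parbf}[1]{\par\medskip\noindent\textbf{#1}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}[lemma]{Claim}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{glob}[lemma]{Global theorem}
\newtheorem{bord}[lemma]{Borderline theorem}

\begin{document}

\title{Global polyhedral approximations\\with a curvature bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every complete Riemannian manifold with cosectional curvature $>\kappa$ is a Lipschitz limit of $\kappa$-polyhedral spaces with curvature $\ge\kappa$. This proves a conjecture of Petrunin. The same holds for upper curvature bounds.

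For $\kappa\ne0$ the inequalities need not be strict. For the lower bound $\kappa=0$ strictness cannot be dropped: we give a counterexample on $\CP^2$.
\end{abstract}

\section*{Introduction}

\parbf{Bounds on cosectional curvature.}
Let $\cC$ be the set of curvature tensors on $\RR^m$ that are finite sums of squares $(\xi\wedge\eta)^2$ of simple $2$-forms. It is a closed convex cone. The curvature tensor $Q$ of the unit sphere lies in its interior. Indeed, the squares of unit simple forms span the space of curvature tensors, and their average is a positive multiple of $Q$.

Following Anton Petrunin \cite{Pet}, we say that a Riemannian manifold $M$ has \emph{cosectional curvature} at least $\kappa$, or at most $\kappa$, if at every point
\[\Rm-\kappa Q\in\cC\qquad\text{or, respectively,}\qquad \kappa Q-\Rm\in\cC .\]
We write this as $\cosec M\ge\kappa$ and $\cosec M\le\kappa$. Strict inequalities refer to the interior of $\cC$; thus $\cosec M\ge\kappa+\eps$ with $\eps>0$ implies $\cosec M>\kappa$. All manifolds are connected, have no boundary, and have dimension $m\ge2$.

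A space glued from simplices of constant curvature $\kappa$ is called \emph{$\kappa$-polyhedral}. Its curvature bounds are understood in the sense of Alexandrov. We say that $M$ is a \emph{Lipschitz limit} of spaces from some class if for each $\eps>0$ it is $(1+\eps)$-bi-Lipschitz homeomorphic to one of them.

Petrunin found that a bound on cosectional curvature is necessary for approximation by polyhedral spaces with the same curvature bound. For lower bounds he proved local sufficiency and conjectured global sufficiency. He confirmed the conjecture when $\cosec M\ge\kappa+\eps$ and a finite cover of $M$ has stably trivial tangent bundle. For upper bounds he treated manifolds diffeomorphic to products of hyperbolic manifolds. Earlier, Ruth Charney, Michael Davis, and G\'abor Moussong \cite{CDM} had constructed nonpositively curved $0$-polyhedral metrics on hyperbolic manifolds. We remove all the topological assumptions.

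\begin{glob}\label{global}
Let $M$ be a complete Riemannian manifold and $\kappa\in\RR$.
\begin{itemize}
\item[(a)] If $\cosec M>\kappa$, then $M$ is a Lipschitz limit of $\kappa$-polyhedral spaces with curvature $\ge\kappa$.
\item[(b)] If $\cosec M<\kappa$, then $M$ is a Lipschitz limit of $\kappa$-polyhedral spaces with curvature $\le\kappa$.
\end{itemize}
\end{glob}

For example, the Fubini--Study metric on $\CP^2$ is a limit of polyhedral metrics with curvature $\ge-\eps$; this was the test case left open in \cite{Pet}. Also, any complete manifold with sufficiently pinched negative curvature carries a locally $\CAT(0)$ metric glued from Euclidean simplices.

If $\kappa\neq0$, then a slight rescaling of $M$ makes a non-strict bound strict. This gives the following.

\begin{cor}
For $\kappa\ne0$, parts (a) and (b) hold under the assumptions $\cosec M\ge\kappa$ and $\cosec M\le\kappa$ respectively.
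\end{cor}

These are exactly the necessary conditions in the local theorems of \cite{Pet}, so for $\kappa\ne0$ one gets a complete description of the Riemannian limits. (The proof of necessity is outlined in \cite{Pet}; see also \cite{LP}. We do not use it.) It is natural to expect the same description for $\kappa=0$. For the lower bound this turns out to be true if the holonomy is generic, and false in general.

\begin{bord}\label{border}\leavevmode
\begin{itemize}
\item[(a)] A closed Riemannian $m$-manifold with $\cosec\ge0$ and restricted holonomy group $\mathrm{SO}(m)$ is a Lipschitz limit of $0$-polyhedral spaces with curvature $\ge0$.
\item[(b)] There are smooth K\"ahler metrics on $\CP^2$ with $\cosec\ge0$ that are not Lipschitz limits of $0$-polyhedral spaces with curvature $\ge0$. They exist arbitrarily $C^1$-close to the Fubini--Study metric.
\end{itemize}
\end{bord}

We do not decide whether the Fubini--Study metric itself is such a limit; see Section~\ref{problems}.

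\parbf{About the proofs.}
From \cite{Pet} we take the idea of writing the curvature tensor as a sum of curvature tensors of convex hypersurfaces, and making each of these hypersurfaces polyhedral. There the hypersurfaces are intersected in an ambient space, which forces the normal bundle to be trivial.

We use no ambient space. The second fundamental form of each hypersurface is regarded as a Riemannian metric on $M$, and the polyhedral hypersurface is replaced by a weighted Voronoi diagram of this metric. We triangulate the overlay of the diagrams and prescribe the edge lengths. Polyhedral approximations given by edge lengths go back to Regge and were studied in \cite{CMS}. Our lengths differ from the geodesic ones by an explicit correction \eqref{lengths}. With this correction, the leading term of each angle defect is a weighted sum of areas of convex polygons, so its sign is under control.

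To keep the simplices from degenerating we choose the weights of the diagrams by the Lov\'asz local lemma. Both the variation of weights and this use of the local lemma come from mesh generation; see \cite{sliver,BDG}.

The counterexample rests on the results of Jeff Cheeger \cite{Ch} and Dmitri Panov \cite{Pan}: the singular set of a nonnegatively curved polyhedral $\CP^2$ is a complex curve. Almost all geodesics in this curve extend forever. So in the limit the curvature is spread along geodesics, and it cannot concentrate near a strictly convex hypersurface. Parts (b) and (a) of the borderline theorem are proved in Appendices \ref{example} and \ref{flow} respectively.

\section{Notation and preliminaries}

\parbf{1.A. Links and curvature bounds.}
Let $P$ be a complete, locally finite, $\kappa$-polyhedral PL manifold. The \emph{link} $\Lk\alpha$ of a simplex $\alpha$ is the spherical complex of unit vectors normal to $\alpha$. By the cosine law, the edge lengths of $\Lk\alpha$ depend smoothly on $\kappa$ and on the squared edge lengths of the simplices containing $\alpha$, as long as these simplices are nondegenerate. We use three standard facts.
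\begin{itemize}
\item If the link of each simplex of codimension $2$ has length $\le2\pi$, then $P$ has curvature $\ge\kappa$ \cite{AKP}.
\item If the link of each vertex is $\CAT(1)$, then $P$ has curvature $\le\kappa$ \cite[II.5.2]{BH}.
\item A finite spherical complex is $\CAT(1)$ if the links of its vertices are $\CAT(1)$ and it has no closed geodesic shorter than $2\pi$ \cite[II.5.4]{BH}.
\end{itemize}

\parbf{1.B. Decomposition of curvature.}
Our sign convention is $Q(v,w,v,w)=|v\wedge w|^2$. In normal coordinates on a Riemannian manifold, if $|v|,|w|\le r$, then
\begin{equation}\label{normal}
d(v,w)^2=|v-w|^2-\tfrac13\Rm(v,w,v,w)+O(r^5).
\end{equation}
For a symmetric bilinear form $s$, let $s\wedge s$ be the curvature tensor such that
\[(s\wedge s)(v,w,v,w)=s(v,v)s(w,w)-s(v,w)^2.\]

\begin{lemma}\label{decomp}
Let $S$ be a continuous field of curvature tensors on $(M,g)$ with values in the interior of $\cC$. Then there are smooth Riemannian metrics $s_1,\dots,s_N\ge g$ and continuous functions $a_0>0$ and $a_1,\dots,a_N\ge0$ on $M$ such that
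\[S=\sum_{i=0}^Na_i\, s_i\wedge s_i,\qquad\text{where}\quad s_0=s_1+\dots+s_N.\]
\end{lemma}

\begin{proof}
If $s$ is positive-definite, then diagonalization shows that $s\wedge s\in\cC$. Conversely, $(\xi\wedge\eta)^2$ is the limit of $s\wedge s$ as $s\to\xi^2+\eta^2$. So the tensors $s\wedge s$ with $s>0$ span a dense convex subcone of $\cC$. Surround $S_x$ by a simplex with vertices in this subcone and apply Carath\'eodory's theorem. We get $N_0=N_0(m)$ positive-definite forms $s_i$ such that $S_x$ is interior to the cone spanned by the $s_i\wedge s_i$. If the forms are extended smoothly, this remains true in a neighborhood of $x$.

The cover by these neighborhoods has a locally finite refinement that splits into $m+1$ families of disjoint open sets. Shrinking it and using cutoff functions, we get $N=(m+1)N_0$ metrics on $M$ such that $S$ is everywhere interior to the cone spanned by the $s_i\wedge s_i$. Multiplying them by positive functions, we achieve $s_i\ge g$.

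If $a_0$ is a small positive function, then $S-a_0\,s_0\wedge s_0$ is still interior to this cone. So it is locally a combination of the $s_i\wedge s_i$, $i\ge1$, with continuous positive coefficients. It remains to apply a partition of unity to the coefficients.
\end{proof}

\parbf{1.C. An identity.}
Let $s$ be a symmetric bilinear form on $\RR^m$ and $q(y)=\frac12s(y,y)$. For a function $U\colon\RR^m\to\RR$ and points $v,w$, set $e=w-v$ and
\[c_{s,U}(v,w)=(U(w)-U(v))^2-(U(v)+U(w))\,s(e,e)-\tfrac1{12}s(e,e)^2.\]

\begin{lemma}\label{identity}
Let $F=q+U$ and $G=F-l$, where $l$ is an affine function. Set $Y=(F-\frac l2)\nabla l-(U+\frac q3)\nabla q$. Then
\[c_{s,U}(v,w)-\tfrac13(s\wedge s)(v,w,v,w)=(G(w)-G(v))^2+2\langle Y(w)-Y(v),e\rangle.\]
\end{lemma}

\begin{proof}
Write $[f]=f(w)-f(v)$ and $z=\frac12(v+w)$. Let $A=s(z,z)$, $B=s(z,e)$, and $C=s(e,e)$. Then $(s\wedge s)(v,w,v,w)=AC-B^2$, and
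\begin{align*}
[G]^2+2\langle[(F-\tfrac l2)\nabla l],e\rangle&=[F]^2=(B+[U])^2,\\
2\langle[U\nabla q],e\rangle&=2B[U]+(U(v)+U(w))C,\\
2\langle[q\nabla q],e\rangle&=2B^2+(A+\tfrac C4)C.
\end{align*}
From the first line subtract the second and one third of the last.
\end{proof}

\parbf{1.D. The local lemma.}
Consider open events $E_A$ in a countable product of intervals $[0,1]$, each depending on a finite set of coordinates. Write $A\sim B$ if these sets intersect. \emph{If $\sum_{B\sim A}\Prob(E_B)\le\frac14$ for each $A$, then some point avoids all the events.} For finitely many events this is \cite[Lemma 5.1.1]{AS} with $x_A=2\Prob(E_A)$. The general case follows by compactness.

\section{Proofs}

In this section we construct the approximations for both parts of the global theorem and prove part (a). Set $\sigma=1$ in case (a) and $\sigma=-1$ in case (b). By Lemma~\ref{decomp},
\begin{equation}\label{Rm}
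\Rm=\kappa Q+\sigma\sum_{i=0}^Na_i\,s_i\wedge s_i .
\end{equation}
Denote by $d$ and $d_i$ the distances of $g$ and $s_i$. Balls are taken with respect to $d$.

\parbf{2.A. Voronoi diagrams.}
A \emph{scale} is a positive Lipschitz function $h$ on $M$. If $M$ is closed, one may take $h$ constant throughout. A statement holds for \emph{sufficiently fine} scales if there is a positive continuous function $\vartheta$ such that it holds whenever both $h$ and its local Lipschitz constant are at most $\vartheta$. Such scales exist: assuming $\vartheta\le1$, let $h(x)$ be the infimum of $\vartheta(y)+\int_\gamma\vartheta$ over all points $y$ and all paths $\gamma$ from $x$ to $y$.

Fix a continuous function $\rho\ge3$ such that $s_1,\dots,s_N\le\frac19\rho(x)^2g$ on $B(x,1)$. We consider only scales so fine that $h$ is $\frac1{10}$-Lipschitz and each ball $B(x,10\rho(x)h(x))$ has the following properties: its radius is less than $1$, the functions $h$ and $\rho$ vary in it by a factor of at most $1.1$, and all $d_i^2$ are smooth on pairs of its points.

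Choose a maximal set $X\subset M$ such that $d(p,p')\ge\min\{h(p),h(p')\}$ for distinct $p,p'\in X$. Its points are called \emph{sites}. Each $x$ lies within $h(x)$ of a site. Given \emph{weights} $\omega_{i,p}\in[0,1]$ for $1\le i\le N$ and $p\in X$, set
\[\varphi_{i,p}(x)=h(p)^2\omega_{i,p}-\tfrac12d_i(p,x)^2,\qquad u_i=\max_{p\in X}\varphi_{i,p}.\]
We have
\begin{equation}\label{far}
u_i(x)\ge-\tfrac1{18}\rho(x)^2h(x)^2,\qquad
\varphi_{i,p}(x)\le2h(x)^2-\tfrac{12}{25}d(p,x)^2 .
\end{equation}
In particular, $\varphi_{i,p}(x)\le u_i(x)-h(x)^2$ if $d(p,x)\ge\rho(x)h(x)$.

A \emph{tuple} is a list $A=(A_1,\dots,A_N)$ of nonempty finite sets of sites. Tuples are ordered by componentwise inclusion. Set $k(A)=\sum_i(|A_i|-1)$. Choose $p_i\in A_i$ and define
\[\Phi_A=(\varphi_{i,p}-\varphi_{i,p_i})_{1\le i\le N,\ p\in A_i\setminus\{p_i\}}\colon M\to\RR^{k(A)}.\]
Call $A$ \emph{small} if its sites lie in one ball $B(x,2\rho(x)h(x))$.

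For a small tuple with $k=k(A)\ge1$, choose a unit vector $\xi_A\in\RR^k$ that minimizes the norm of the differential of $\langle\xi_A,\Phi_A\rangle$ at $p_1$. This differential does not depend on the weights. We want the weights to satisfy
\begin{equation}\label{generic}
|\langle\xi_A,\Phi_A(p_1)\rangle|\ge\eta_A\,h(p_1)^2 .
\end{equation}
Some coordinate of $\xi_A$ is at least $k^{-1/2}$ in absolute value, and the corresponding weight $\omega_{i,p}$ enters only one component of $\Phi_A$. So for independent uniform weights, \eqref{generic} fails with probability at most $8\sqrt k\,\eta_A$.

By a packing argument, the number and the sizes of the small tuples containing a site $p$ are bounded locally uniformly in $p$, independently of $h$. Hence, by 1.D, we can choose the weights so that \eqref{generic} holds for all small tuples with $k\ge1$, where $\eta_A$ is a positive continuous function of $p_1$ that \emph{does not depend on $h$}. Fix these choices for each scale.

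For $x\in M$, define the tuple $A(x)$ by $A_i(x)=\{p:\varphi_{i,p}(x)=u_i(x)\}$. A tuple \emph{occurs} if it has this form. For an occurring tuple $A$, choose a point $b_A$ that maximizes the function
\[\mathrm{gap}_A=\min\{\,u_i-\varphi_{i,p}: 1\le i\le N,\ p\notin A_i\,\}\]
on the compact set $\{x:A(x)\supset A\}$. The maximum is positive, so $A(b_A)=A$. Let $T$ be the abstract simplicial complex with vertices $b_A$ whose simplices correspond to chains of occurring tuples.

\parbf{2.B. Blow-ups.}
A \emph{blow-up sequence} consists of scales $h_n$ and points $x_n\to x$ such that $r_n=h_n(x_n)\to0$ and $h_n/r_n\to1$ uniformly on $B(x_n,Rr_n)$ for each $R$. We will use the following principle.

\smallskip
\emph{Suppose that a property of pairs $(h,x)$ holds for some term of every blow-up sequence. Then it holds at all points for all sufficiently fine scales.}
\smallskip

Indeed, for each $x$ there is $\delta>0$ such that the property holds on $B(x,\delta)$ whenever $h$ and its local Lipschitz constant are at most $\delta$ on $B(x,1)$. Otherwise the counterexamples would form a blow-up sequence. Now take a locally finite cover by such balls.

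Given a blow-up sequence, identify the tangent spaces at $x_n$ with $\RR^m$ by converging orthonormal frames, and use the coordinates $y\mapsto\exp_{x_n}(r_ny)$. We pass to diagonal subsequences without further notice. The sets of sites converge to a $1$-separated and $1$-dense subset of $\RR^m$, and we label sites by their limits. We may assume that the weights and the vectors $\xi_A$ converge, and that the choices of $p_i$ stabilize. In the limit, $s_i$ and $a_i$ stand for their values at $x$, and $q_i(y)=\frac12s_i(y,y)$.

The functions $r_n^{-2}\varphi_{i,p}$ converge to $\omega_{i,p}-q_i(y-p)$ in $C^1$ on bounded sets. So $r_n^{-2}\Phi_A$ converges to an affine map $L_A$. By \eqref{far}, the functions $r_n^{-2}\mathrm{gap}_A$ and $r_n^{-2}u_i$ converge locally uniformly. Denote the limit of the latter by $U_i$. Then
\[F_i(y):=q_i(y)+U_i(y)=\max_p\{\,s_i(p,y)-q_i(p)+\omega_{i,p}\,\}\]
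is convex and piecewise affine. Define the tuples $A(y)$ as before. The nonempty sets $\{y:A(y)=A\}$ are the relatively open faces of a decomposition $\mathcal D$ of $\RR^m$ into convex polytopes. It is the common refinement of the decompositions into the domains of linearity of $F_1,\dots,F_N$.

\begin{claim}\label{stable}
If a tuple $A$ occurs in the limit, then its face has codimension $k(A)$, it occurs for all large $n$, and the points $b_A$ subconverge to a point of the open face. Any other tuple occurs for only finitely many $n$.
\end{claim}

\begin{proof}
Let $A=A(y)$. By \eqref{far}, $A$ is small for large $n$. Suppose $L_A$ is not surjective. Then, by the choice of $\xi_A$, its limit $\xi$ makes $\langle\xi,L_A\rangle$ constant. This constant vanishes since $L_A(y)=0$, which contradicts \eqref{generic}.

So $L_A$ is surjective, and the face has codimension $k(A)$. Moreover, the components of $L_A$ can be given arbitrary small values near $y$. Hence every tuple $A'\subset A$ occurs in the limit as well.

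By the implicit function theorem, $\Phi_A$ has zeros $y_n\to y$. The rescaled gap at $y_n$ converges to the gap at $y$, which is positive. So $A$ occurs for large $n$. The points $b_A$ stay bounded by \eqref{far}, and by their definition each of their limit points has a positive gap. Such a point lies in the open face.

Finally, suppose that a tuple $A'$ occurs for infinitely many $n$. Then $A'\subset A(y)$ for some limit point $y$, so $A'$ occurs in the limit.
\end{proof}

Let $T_\infty$ be the barycentric subdivision of $\mathcal D$, with the limits of the $b_A$ as the centers of faces. The vertices of a simplex of $T$ have a site in common, so they lie in $B(b,\frac52\rho(b)h(b))$ for any one of them, $b$. Thus the claim says that on each bounded set and for large $n$, the complex $T$ is isomorphic to $T_\infty$, and its vertices $v_n$ converge to the corresponding vertices $v$ of $T_\infty$.

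Fix a proper smooth embedding of $M$ in a Euclidean space, and a smooth retraction $\mathrm{pr}$ of a neighborhood onto $M$. For fine scales, the formula
\[H\bigl(\textstyle\sum\theta_jb_j\bigr)=\mathrm{pr}\bigl(\textstyle\sum\theta_jb_j\bigr)\]
defines a proper map $H\colon|T|\to M$. It sends each simplex with a vertex $b$ into $B(b,3\rho(b)h(b))$.

In a blow-up, identify $|T|$ locally with $|T_\infty|=\RR^m$. Then $H$ converges to the identity in $C^1$ on each simplex. So on any fixed ball both $H-\mathrm{id}$ and its Lipschitz constant tend to zero. Therefore $x_n$ has exactly one preimage for large $n$. By the principle, $H$ is a homeomorphism for sufficiently fine scales. Likewise $T$ is a PL manifold, since its stars are isomorphic to stars in triangulations of~$\RR^m$.

\parbf{2.C. A strictly convex function.}
The functions $F_1,\dots,F_N$ bend only along the faces of $\mathcal D$. We need one more function that bends along every $(m-1)$-simplex of $T_\infty$. Given a continuous function $\tau\colon M\to(0,1)$, define $u_0$ on the vertices of $T$ by
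\[u_0(b_A)=u_1(b_A)+\dots+u_N(b_A)-h(b_A)^2\,\tau(b_A)^{k(A)+1}.\]
In a blow-up, $r_n^{-2}u_0$ converges to $U_0=F_0-q_0$, where
\[F_0(b_A)=F(b_A)-\tau(x)^{k(A)+1},\qquad F=F_1+\dots+F_N.\]
Extend $F_0$ affinely to the simplices of $T_\infty$.

\begin{claim}\label{strict}
One can choose $\tau$ so that in every blow-up $F_0$ is convex and has different gradients on any two adjacent $m$-simplices.
\end{claim}

\begin{proof}
Two adjacent $m$-simplices have vertices $b_0,\dots,b_j,\dots,b_m$ and $b_0,\dots,b_j',\dots,b_m$. Here $b_l$ is the center of a face $Z_l$ of $\mathcal D$ of codimension $l$. There is a unique affine relation
\[\lambda b_j+(1-\lambda)b_j'=\sum_{l\ne j}\beta_lb_l,\qquad 0<\lambda<1,\quad\sum_{l\ne j}\beta_l=1.\]
We have to make the following quantity positive:
\[\mathrm{bend}(F_0)=\lambda F_0(b_j)+(1-\lambda)F_0(b_j')-\sum_{l\ne j}\beta_lF_0(b_l).\]

Consider all configurations $(b_0,\dots,b_m,b_j')$ that appear in blow-ups with $x$ in a given compact set. Up to translation, they form a compact family. Indeed, given a sequence of them, recenter each blow-up sequence at $b_m$ and take a sufficiently late term of each. These terms form a new blow-up sequence, and by Claim~\ref{stable} its limit contains a limit of the given configurations. Hence the estimates below are uniform over this family.

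Suppose $j=0$. The common facet lies in a face with $k(A)=1$. Across this face $\nabla F$ jumps by $\nabla q_i(p-p')$ for some $i$ and distinct sites $p,p'$. This vector has length at least $1$. Since $F$ is convex, $\mathrm{bend}(F)$ has a positive lower bound, and $\mathrm{bend}(F_0)=\mathrm{bend}(F)+O(\tau)$.

Suppose $j\ge1$. The simplices $b_{j-1}b_j\dots b_m$ and $b_{j-1}b_j'\dots b_m$ are adjacent and have full dimension in $Z_{j-1}$. So $\beta_l=0$ for $l<j-1$, and $\mathrm{bend}(F)=0$. Further, $\beta_{j-1}>0$. For $j=m$ it equals $1$. For $j<m$, apply to the relation an affine function that vanishes on $Z_{j+1}$ and is positive on the rest of $Z_{j-1}$. Therefore
\[\mathrm{bend}(F_0)=\beta_{j-1}\tau^j+O(\tau^{j+1}).\]
In both cases the bend is positive for $\tau(x)$ below a locally uniform threshold.
\end{proof}

Fix such a function $\tau$. It does not depend on the scale.

\parbf{2.D. Edge lengths.}
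Assign to each edge $vw$ of $T$ the length $\ell(v,w)$ defined by
\begin{equation}\label{lengths}
\begin{aligned}
\ell(v,w)^2=d(v,w)^2&+\sigma\sum_{i=0}^N\frac{a_i(v)+a_i(w)}2\Bigl[(u_i(v)-u_i(w))^2\\
&-(u_i(v)+u_i(w))\,d_i(v,w)^2-\tfrac1{12}d_i(v,w)^4\Bigr].
\end{aligned}
\end{equation}
In a blow-up, write $t=r_n^2$. By \eqref{normal},
\begin{equation}\label{expansion}
\frac{\ell(v_n,w_n)^2}t=|v_n-w_n|^2-\frac t3\Rm(v,w,v,w)+\sigma t\sum_{i=0}^Na_i\,c_{s_i,U_i}(v,w)+o(t).
\end{equation}
In particular, the rescaled lengths converge to those of $T_\infty$, while the curvature $\kappa$ rescales to $\kappa t\to0$. By the principle, for sufficiently fine scales the lengths $\ell$ define a $\kappa$-polyhedral space $P$.

Identify $P$ with $|T|$ by barycentric coordinates; for $\kappa\ne0$ use the central projection to the sphere or the hyperboloid. In a blow-up, both the metric of $P$ and $H^*g$ converge on each simplex to the Euclidean metric. So for any $\eps>0$ and sufficiently fine scales, $H\colon P\to M$ is $(1+\eps)$-bi-Lipschitz. In particular, $P$ is complete. It remains to check the curvature bound.

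\parbf{2.E. Links.}
Fix a blow-up and a simplex $\alpha$ of $T_\infty$ of codimension $\nu\ge2$. Denote by $\Lk_n\alpha$ its link in the $n$-th space $P$. The simplices containing $\alpha$ project along $\alpha$ to a complete simplicial fan $\mathcal F$ in $\alpha^\perp=\RR^\nu$.

Subtract from $F_i$ an affine function so that the difference $G_i$ vanishes on $\alpha$. On the star of $\alpha$, the function $G_i$ factors through the projection. So we may regard it as a convex function on $\RR^\nu$ that is linear on the cones of $\mathcal F$. It is the support function of a convex polytope $K_i$. By Claim~\ref{strict}, the domains of linearity of $G_0$ contain no lines. Hence \emph{$K_0$ has nonempty interior}.

\begin{lemma}\label{link}
The Euclidean cone over $\Lk_n\alpha$ is isometric to $(\RR^\nu,g_n)$, where $g_n$ is constant on each cone of a fan $\mathcal F_n$. The fan $\mathcal F_n$ is isomorphic to $\mathcal F$ and converges to it, and
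\[g_n=\langle\ ,\ \rangle+\sigma t\sum_{i=0}^Na_i\,(dG_i)^2+o(t).\]
Here $dG_i$ is taken on the corresponding cone of $\mathcal F$.
\end{lemma}

\begin{proof}
Let $Y_i$ be given by Lemma~\ref{identity} for $s_i$, $U_i$, and $G_i$. Move each vertex $v_n$ of the star of $\alpha$ to
\[v_n'=v_n+\sigma t\sum_ia_iY_i(v).\]
Let $D$ be the distance of the model space of curvature $\kappa t$, written in normal coordinates. Combining \eqref{normal}, \eqref{Rm}, \eqref{expansion}, and Lemma~\ref{identity}, we get
\begin{equation}\label{main}
\frac{\ell(v_n,w_n)^2}t=D(v_n',w_n')^2+\sigma t\sum_ia_i\,(G_i(w)-G_i(v))^2+o(t).
\end{equation}

The lengths $D(v_n',w_n')$ alone describe a star that lies in the model space. Its link is a triangulation of the unit sphere in $\RR^\nu$, whose vertices $z_n$ converge to the unit generators $z$ of $\mathcal F$. Let $\mathcal F_n$ be the fan spanned by the $z_n$.

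The link depends smoothly on the squared lengths and the curvature. So, up to $o(t)$, the effect of the second term in \eqref{main} may be computed on the limit Euclidean star. There this term adds $\sigma t\sum a_i(dG_i)^2$ to the metric, and the result still splits as a product along $\alpha$. Set $\beta(z,z')=\sum a_iG_i(z)G_i(z')$. It follows that the cosine of the edge $zz'$ of $\Lk_n\alpha$ equals
\[\frac{\langle z_n,z_n'\rangle+\sigma t\beta(z,z')}{\sqrt{(1+\sigma t\beta(z,z))(1+\sigma t\beta(z',z'))}}+o(t).\]
Send each vertex $z$ of $\Lk_n\alpha$ to $z_n/\sqrt{1+\sigma t\beta(z,z)}$, and extend linearly to the cones. The resulting metric satisfies $g_n(z_n,z_n')=\langle z_n,z_n'\rangle+\sigma t\beta(z,z')+o(t)$ for all generators $z,z'$ of a cone, as required.
\end{proof}

For a curve in $\RR^\nu\setminus\{0\}$, denote by $\mathcal L_n$ and $\mathcal L$ the lengths of its radial projections to $\Lk_n\alpha$ and to the round unit sphere respectively.

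\begin{lemma}\label{area}
Let $\gamma(\theta)=e_1\cos\theta+e_2\sin\theta$ be a unit-speed great circle. There is $W>0$ with the following property. If $\gamma_n\colon[0,\ell_n]\to\RR^\nu$ are piecewise smooth curves such that $\ell_n\to2\pi$ and both $\gamma_n-\gamma$ and $\gamma_n'-\gamma'$ tend to zero uniformly, then
\[\mathcal L_n(\gamma_n)=\mathcal L(\gamma_n)-\sigma tW+o(t).\]
\end{lemma}

\begin{proof}
Set $f_i=G_i\circ\gamma$. For either metric, the speed of the radial projection is $|\gamma_n\wedge\gamma_n'|/|\gamma_n|^2$. By Lemma~\ref{link}, the ratio of the two speeds is $1+\sigma t\,\psi_n$, where the functions $\psi_n$ are uniformly bounded.

For all but finitely many $\theta$, an arc of $\gamma$ around $\gamma(\theta)$ lies in one relatively open cone of $\mathcal F$. For large $n$, any cone of $\mathcal F_n$ containing $\gamma_n(\theta)$ corresponds to a cone of $\mathcal F$ containing this arc. On such a cone, $dG_i(\gamma(\theta))=f_i(\theta)$ and $dG_i(\gamma'(\theta))=f_i'(\theta)$. Hence $\psi_n\to\frac12\sum a_i(f_i'^2-f_i^2)$ almost everywhere. This gives the formula with
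\[W=\sum_{i=0}^N\frac{a_i}2\int_0^{2\pi}(f_i^2-f_i'^2)\,d\theta.\]
Note that $f_i$ is the support function of the projection of $K_i$ to the plane of $\gamma$. So $\frac12\int(f_i^2-f_i'^2)$ is the area of this projection. All these areas are nonnegative, the one for $K_0$ is positive, and $a_0>0$.
\end{proof}

\begin{proof}[Proof of part (a) of the global theorem]
Apply Lemma~\ref{area} with $\nu=2$ and $\gamma_n=\gamma$. The total angle around $\alpha$ is
\begin{equation}\label{angle}
2\pi-\sigma tW+o(t).
\end{equation}
For $\sigma=1$ and large $n$ it is less than $2\pi$. By the principle, for sufficiently fine scales this holds for all simplices of codimension $2$. By 1.A, $P$ has curvature $\ge\kappa$.
\end{proof}

\section{Curvature bounded above}

For an upper bound, the angles around simplices of codimension $2$ are not enough. We must also exclude short closed geodesics in all the other links.

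\begin{proof}[Proof of part (b) of the global theorem]
Now $\sigma=-1$. By the principle and 1.A, it suffices to show that in a blow-up $\Lk_n\alpha$ is $\CAT(1)$ for large $n$. We use induction on the codimension $\nu$. The case $\nu=2$ follows from \eqref{angle}.

Let $\nu\ge3$. The links of vertices of $\Lk_n\alpha$ are links of simplices of codimension $\nu-1$, so they are $\CAT(1)$ for large $n$. Suppose that for infinitely many $n$ there is a closed geodesic $\gamma_n$ in $\Lk_n\alpha$ of length $\ell_n<2\pi$. View it as a periodic unit-speed curve in the unit sphere of $(\RR^\nu,g_n)$.

\emph{The curve has a bounded number of breaks on $[0,2\pi]$.}
Since the fans converge, there is $\delta\in(0,1)$, independent of $n$, such that every arc of length $\le\delta$ lies in the open star of a vertex. This star is locally isometric to an open subset of the spherical suspension over the link of the vertex. The suspension is $\CAT(1)$, so a local geodesic of length $<\pi$ in it is determined by its ends. A segment in a simplex is a local geodesic. Hence our arc meets each closed simplex in at most one segment, which bounds the number of breaks. The same argument shows that $\ell_n>\delta$.

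\emph{The curve is $O(t)$-close to a great circle.}
Between the breaks, $\gamma_n''+\gamma_n=0$. At a break, the backward and forward velocities make angle $\pi$ in the metric $g_n$. On every cone $g_n=\langle\ ,\ \rangle+O(t)$, so the spaces of directions of the two metrics are $(1+O(t))$-bi-Lipschitz. Thus the Euclidean angle is $\pi-O(t)$, and $\gamma_n'$ jumps by $O(t)$.

It follows that on $[0,2\pi]$ the curve $\gamma_n$ is $O(t)$-close, together with its velocity, to a unit-speed great circle. We may assume that these circles converge. Since $\gamma_n$ closes up at time $\ell_n\in(\delta,2\pi)$, we get $\ell_n\to2\pi$, and $\gamma_n|_{[0,\ell_n]}$ goes once around its circle.

On the round sphere, the nearest-point projection to a great circle is $(1+O(t^2))$-Lipschitz in its $O(t)$-neighborhood. Hence $\mathcal L(\gamma_n|_{[0,\ell_n]})\ge2\pi-O(t^2)$. By Lemma~\ref{area},
\[\ell_n\ge2\pi+tW+o(t)>2\pi\]
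for large $n$, a contradiction.
\end{proof}

\section{Problem section}\label{problems}

\emph{Is the Fubini--Study metric on $\CP^2$ a limit of nonnegatively curved $0$-polyhedral metrics?} This question of Petrunin \cite{Pet,gallery} remains open. The obstruction in Appendix~\ref{example} detects concentration of scalar curvature, so it says nothing about a homogeneous metric. It does show that a positive answer cannot come from a construction that uses only the condition $\cosec\ge0$. We do not know whether any smooth metric on $\CP^2$ is such a limit.

\medskip

\emph{Is every closed manifold with $\cosec\le0$ a Lipschitz limit of nonpositively curved $0$-polyhedral spaces?} By the global theorem, it is a limit of $\eps$-polyhedral spaces with curvature $\le\eps$ for any $\eps>0$. Complex hyperbolic surfaces are the natural test case.

\appendix

\section{Example with nonnegative cosectional curvature and no approximation}\label{example}

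First we derive a necessary condition that is not pointwise. In this appendix $C$ denotes various absolute constants.

\begin{prop}\label{obstruction}
Suppose that a smooth Riemannian metric $g$ on $M=\CP^2$ is a Lipschitz limit of $0$-polyhedral spaces $P_n$ with curvature $\ge0$. Then for any continuous function $\chi\ge0$,
\[\int_M\chi\,\Sc\,d\!\vol\le C\sqrt{\vol M}\cdot\sup_\gamma\int_0^1\chi(\gamma(\theta))\,d\theta,\]
where $\gamma$ runs over the unit-speed geodesics of $g$.
\end{prop}

\begin{proof}
Regard the $P_n$ as metrics on $M$. Let $\mu_n$ be the sum of the area measures of the $2$-simplices of $P_n$, each multiplied by its angle defect.

Any triangulated $4$-manifold is PL, so the following results apply to $P_n$; see \cite{Ch} and \cite[1.5, 1.11, 2.3, 3.5]{Pan}. The holonomy of $P_n$ is unitary. The parallel complex structure extends over the singularities and makes $P_n$ a smooth complex surface. The singular set is a complex curve $\Gamma$. If $\delta_j$ is the angle defect along its component $\Gamma_j$, then
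\[\sum_j\delta_j[\Gamma_j]=2\pi c_1.\]
Finally, near all but finitely many points of $\Gamma$, the space is the product of a two-dimensional cone and a plane.

\emph{Step 1: the total mass of $\mu_n$.}
The K\"ahler form $\omega$ is constant on the simplices and agrees on their common faces. So it defines a cohomology class, and $[\omega]^2=2\vol P_n>0$. Hence the signature is $1$. The Euler characteristic is $3$, so $c_1^2=2\cdot3+3\cdot1=9$. Since $b_2=1$,
\[\mu_n(M)=2\pi\,c_1\cdot[\omega]=6\pi\sqrt{2\vol P_n}.\]
Pass to a subsequence so that $\mu_n$ converges weakly to a measure $\mu$.

\emph{Step 2: $\mu$ is spread along geodesics.}
Away from a finite set, $\Gamma$ is a flat surface with locally constant angle defect, and its geodesics are local geodesics of $P_n$. Almost all of them avoid this finite set and are defined for all time. The geodesic flow of $\Gamma$ preserves the Liouville measure weighted by the defect. Therefore
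\[\int\chi\,d\mu_n\le\mu_n(M)\cdot\sup_\gamma\int_0^1\chi(\gamma(\theta))\,d\theta,\]
where $\gamma$ runs over the unit-speed local geodesics of $P_n$.

Local geodesics are quasigeodesics. Under convergence without collapse, limits of quasigeodesics are quasigeodesics; in a Riemannian manifold these are unit-speed geodesics \cite[5.1]{semiconcave}. So the same inequality holds for $\mu$ and the geodesics of $g$.

\emph{Step 3: $\Sc\cdot\vol\le C\mu$.}
This would follow from the convergence of curvature stated in \cite[Appendix B]{Pet}; we give a direct proof. By differentiation of measures, it suffices to show that for each $x$
\begin{equation}\label{density}
\Sc(x)\le C\liminf_{r\to0}r^{-4}\mu(\bar B(x,6r)).
\end{equation}

Fix a small $r$ and a large $n$, and use normal coordinates at $x$. Choose $y_0,\dots,y_3$ independently and uniformly in $B(x,r)$. Almost surely, the geodesic triangle $y_1y_2y_3$ in $P_n$ is unique. Parametrize it by $\gamma\colon[0,3]\to M$, spending unit time at constant speed on each side. Span it by the disc
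\[D(s,\theta)=(1-s)y_0+s\gamma(\theta),\qquad s\in[0,1].\]
This map is $Cr$-Lipschitz, and its image lies in $B(x,5r)$.

Since the curvature is nonnegative, for fixed $y_1$ and $\theta\in[\frac12,1]$ the map $y_2\mapsto\gamma(\theta)$ shrinks distances by a factor of at most $2$. Using symmetry, we see that each random point $\gamma(\theta)$ has density at most $Cr^{-4}$. The same holds for $D(s,\theta)$: condition on $y_0$ if $s\ge\frac12$, and on $\gamma$ otherwise.

The $\lambda$-neighborhood of the $j$-skeleton has volume $O(\lambda^{4-j})$. Testing on a $\lambda$-grid of parameters and letting $\lambda\to0$, we conclude that almost surely $\gamma$ misses the $2$-skeleton and $D$ misses the $1$-skeleton.

Let $y\mapsto Ay+b$ be the affine holonomy along $\gamma$. Near the image of $D$, round off the normal cone of each $2$-simplex within a small radius $\lambda$. For large $n$ all defects $\delta$ are less than $\pi$. So this can be done with bi-Lipschitz constant $2$ and curvature at most $C\delta/\lambda^2$. Let $k_\lambda$ be the sum, over the $2$-simplices, of $\delta/\lambda^2$ times the indicator of the $\lambda$-neighborhood. The rounded metric is smooth and its connection has no torsion. So for small $\lambda$ the usual estimate of holonomy by curvature gives
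\[|A-1|+|b|/r\le Cr^2\iint k_\lambda(D(s,\theta))\,ds\,d\theta.\]
By Fatou's lemma and the density bound,
\[\mathbb E\bigl(|A-1|+|b|/r\bigr)\le Cr^{-2}\mu_n(\bar B(x,6r)).\]

The sides of the triangle develop to vectors $v_1,v_2,v_3$ with sum $b$. Its exterior angles are $\angle(v_1,v_2)$, $\angle(v_2,v_3)$, and $\angle(v_3,Av_1)$. They add up to $2\pi$ if $A=1$ and $b=0$. Let $\Omega$ be the event that the coordinate distances between $y_1,y_2,y_3$ are at least $r/2$. On $\Omega$, the angle excess $e_n$ of the triangle is therefore at most $C(|A-1|+|b|/r)$.

Let $e$ be the excess of the triangle $y_1y_2y_3$ in $g$. Both $e_n$ and $e$ are nonnegative. Angles are lower semicontinuous under convergence with a lower curvature bound, so $e\le\liminf e_n$. Hence
\[\mathbb E(e\cdot 1_\Omega)\le Cr^{-2}\mu(\bar B(x,6r)).\]
For a triangle of fixed shape and $r\to0$, the excess $e$ is its area times the sectional curvature of its plane, up to $o(r^2)$. Our distribution of triangles is $\mathrm O(4)$-invariant. So $\Sc(x)\le C\liminf r^{-2}\,\mathbb E(e\cdot1_\Omega)$, and \eqref{density} follows.

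The three steps together prove the proposition.
\end{proof}

\begin{proof}[Proof of part (b) of the borderline theorem]
Consider the function
\[f=\frac{|z_1|^2+|z_2|^2}{|z_0|^2+|z_1|^2+|z_2|^2}\]
on $\CP^2$. Its only zero is a nondegenerate minimum. Fix a small $c>0$ such that on $\{f\le2c\}$ it has no other critical point and its Fubini--Study Hessian is positive-definite.

For $0<\eta<c/4$, choose a smooth function $\psi\ge0$ with integral $1$ and support in $[c-\eta,c+\eta]$. Let $\Psi$ be the solution of $\Psi''''=\psi$ that vanishes near $0$. Its first three derivatives are bounded by $1$ on $[0,1]$. Let $g$ be the metric with K\"ahler form
\[\omega_{FS}-\eps\,i\partial\bar\partial(\Psi\circ f).\]
It is $O(\eps)$-close to the Fubini--Study metric in $C^1$, uniformly in $\eta$. The formula
\[R_{j\bar kp\bar q}=-\partial_p\partial_{\bar q}g_{j\bar k}+g^{a\bar b}\,\partial_pg_{j\bar b}\,\partial_{\bar q}g_{a\bar k}\]
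shows that
\[\Rm=R'+c_0\,\eps\,\psi(f)\,(df\wedge Jdf)^2.\]
Here $c_0>0$ is a constant, and $R'$ is a K\"ahler curvature tensor that is $O(\eps)$-close to the Fubini--Study one, uniformly in $\eta$.

A K\"ahler curvature tensor is determined by its holomorphic sectional curvatures. So the tensors $(\xi\wedge J\xi)^2$ span the space of such tensors. The Fubini--Study tensor is a positive multiple of their average over unit $\xi$. Hence it lies in the relative interior of the cone they generate. Fix any $\eps>0$ so small that, for all $\eta$, we have $R'\in\cC$ and the $g$-Hessian of $f$ is uniformly positive on $\{f\le2c\}$. Then $g$ has $\cosec\ge0$.

Choose a continuous function $0\le\chi\le1$ that equals $1$ on $\{|f-c|\le\eta\}$ and vanishes outside $\{|f-c|\le2\eta\}$. The scalar curvature of $R'$ is nonnegative. So by the coarea formula, $\int\chi\Sc\,d\!\vol$ has a positive lower bound independent of $\eta$.

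On the other hand, let $\gamma\colon[0,1]\to\CP^2$ be a unit-speed geodesic. The function $f\circ\gamma$ is uniformly Lipschitz, so only a bounded number of components of $\{f\circ\gamma<2c\}$ meet $\{f\circ\gamma\le\frac32c\}$. On each of them $(f\circ\gamma)''$ has a uniform positive lower bound. Hence
\[\int_0^1\chi(\gamma(\theta))\,d\theta=O(\sqrt\eta).\]
For small $\eta$, the inequality of Proposition~\ref{obstruction} fails.
\end{proof}

\section{Ricci flow and how it makes the bound strict}\label{flow}

Ricci flow has been applied to the opposite problem of smoothing polyhedral spaces \cite{LMPS,BC}. Here we use it to reduce part (a) of the borderline theorem to the global theorem. The argument follows the scheme of Hamilton \cite{Ham} and Brendle--Schoen \cite{BS}; we claim no priority for the invariance of $\cC$.

\begin{proof}[Proof of part (a) of the borderline theorem]
Let $g_t$, $t\in[0,t_0]$, be the Ricci flow that starts at the given metric. It suffices to show that $g_t$ has $\cosec>0$ for small $t>0$. By the Ambrose--Singer theorem, $\mathfrak{so}(m)$ is spanned by finitely many curvature endomorphisms transported along fixed paths. This is an open condition. So we may assume that all $g_t$ have restricted holonomy $\mathrm{SO}(m)$.

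In evolving orthonormal frames, $(\partial_t-\Delta)\Rm=\mathcal Q(\Rm,\Rm)$. Here $\mathcal Q$ is a symmetric bilinear operation on curvature tensors, the polarization of Hamilton's $R^2+R^\#$. For unit simple $2$-forms $\beta$ and $\beta'$,
\[\mathcal Q(\beta^2,\beta'^2)=c'\langle\beta,\beta'\rangle(\beta\otimes\beta'+\beta'\otimes\beta)+c''[\beta,\beta']^2,\]
where $c',c''>0$ are constants. Thus $\mathcal Q(\beta^2,\beta'^2)+c'(\beta^2+\beta'^2)$ has nonnegative curvature operator, and it is supported on a subspace of dimension at most $4$. In these dimensions, tensors with nonnegative curvature operator belong to $\cC$; this is the dual form of Thorpe's characterization, see \cite[1.E]{Pet}.

By bilinearity, $\mathcal Q(R,R)+C\Sc(R)R\in\cC$ for all $R\in\cC$ and some constant $C$. So $\cC$ is preserved by the equation $R'=\mathcal Q(R,R)$. By Hamilton's maximum principle \cite{Ham}, it is preserved by the Ricci flow. Moreover, for a large constant $\Lambda$,
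\[(\partial_t-\Delta)(e^{\Lambda t}\Rm)\in\cC.\]

Suppose that $\Rm$ lies on the boundary of $\cC$ at some point and some time $t\in(0,t_0)$. Choose a frame at this point and a nonzero linear functional $S$ that is nonnegative on $\cC$ and vanishes on $\Rm$ in this frame. Then $u=S(e^{\Lambda t}\Rm)$ is a smooth nonnegative function on the bundle of orthonormal frames over $M\times(0,t_0)$. It satisfies $\sum_jX_j^2u\le\partial_tu$, where the $X_j$ are the standard horizontal fields. By Bony's maximum principle (see \cite{BS}), the zero set of such a function contains, with each of its points, every curve through this point that is tangent to the span of the $X_j$.

So at time $t$ the function $u$ vanishes on a whole $\mathrm{SO}(m)$-orbit of frames over every point of $M$. Averaging over the orbit, we get $\Sc\cdot S(Q)=0$. Since $Q$ is interior to $\cC$, we have $S(Q)>0$. Hence $\Sc\equiv0$, and as $\Rm\in\cC$, the metric $g_t$ is flat. This contradicts the assumption on holonomy.
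\end{proof}

\end{document}
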